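# A subexponential lower bound for Random-Edge on minimum cost flow problems

Claude

*Autonomous unpublished manuscript*

## Abstract

Random-Edge, which lets a uniformly random improving variable enter the basis, is the simplest randomized pivoting rule for the simplex algorithm. Friedmann, Hansen and Zwick showed that it may need $2^{\tilde\Omega(\sqrt[4]{m})}$ pivots on linear programs derived from Markov decision processes, and noted that it is polynomial on shortest paths problems. We show that, with high probability, it needs $2^{\Omega(\sqrt m)}$ pivots on certain *minimum cost flow* problems with $m$ arcs. Total unimodularity is therefore not enough to make Random-Edge polynomial. The networks are planar and have treewidth at most 3, and all the pivots counted are non-degenerate. The lower bound extends to biased versions of the rule, to transportation problems, and to the dual network simplex algorithm. The same construction gives a $2^{\Omega(m/\log m)}$ lower bound for Cunningham's round-robin rule, even when the arcs are scanned in a random order.

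## 1 Introduction

The simplex algorithm of Dantzig [4] solves a linear program by moving between adjacent bases, with a *pivoting rule* selecting one of the improving moves. Klee and Minty [14] showed that Dantzig's own rule may take exponential time, and many other deterministic rules have since met the same fate. Randomization helps. The Random-Facet rule of Kalai [12] and of Matoušek, Sharir and Welzl [15] makes a subexponential expected number of pivots on every linear program.

Random-Edge is a much simpler rule, as it just picks an improving move uniformly at random. Matoušek and Szabó [16], and later Hansen and Zwick [11], obtained superpolynomial lower bounds for it on abstract cubes. Friedmann, Hansen and Zwick [9] obtained a $2^{\tilde\Omega(\sqrt[4]{m})}$ lower bound on actual linear programs. These come from Markov decision processes (MDPs), and the proof relies on exponentially small transition probabilities. In [10] the same authors showed that, for Random-Facet, the probabilities can be dispensed with, since shortest paths problems are already hard. They pointed out that Random-Edge is polynomial on shortest paths problems.

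This leaves the question of whether Random-Edge is polynomial on *minimum cost flow* problems, one of the main applications of the simplex algorithm. Zadeh [18] showed that Dantzig's rule is exponential on such problems, while Orlin [17] found a polynomial rule for them. Dyer and Frieze [7] and Eisenbrand and Vempala [8] showed that other random walks solve all totally unimodular programs in polynomial time. To our knowledge, no superpolynomial lower bound for Random-Edge was known on any totally unimodular program.

We answer the question in the negative, with a $2^{\Omega(\sqrt m)}$ lower bound on planar networks with $m$ arcs. The exponent is larger than that of [9], although the programs are far more special. The bound survives any bias, by a constant factor, in the choice of the entering arc.

Our proof also applies to the round-robin rule, which Cunningham [3] proposed for network problems. Avis and Friedmann [2] proved an exponential lower bound for this rule on MDPs, with a scanning order tailored to the instance. On networks we obtain $2^{\Omega(m)}$ when the arcs are scanned in order of cost, and $2^{\Omega(m/\log m)}$ when the order is random.

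The guiding idea is that of [10]: simulate a counter in a purely combinatorial network, and tame the random choices by replacing single edges with long paths. In [10] a path makes an edge disappear sooner, whereas here it makes an edge enter later. The use of a long sequence of pivots as a timer goes back to [9]. Our counter is a variant of Zadeh's network [18], in the form given by Disser and Skutella [5]. The new ingredient is a ring of shifted copies of the counter. The algorithm is allowed to make wrong choices in every copy, and the other copies hold it back until it has undone them.

Sections 2 and 3 define the pivoting rules and the flow problems. Section 4 outlines the argument and Section 5 gives the construction. The lower bounds are proved in Sections 6 and 7, and are carried over to related settings in Section 8. Section 9 lists some open problems.

## 2 Random-Edge and Round-Robin

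Consider a linear program $\min\{c^Tx : Ax=b,\ x\ge0\}$ and a feasible basis. A variable is *improving* if its reduced cost is negative. A *pivot* brings an improving variable into the basis, and the ratio test determines the variable that leaves.

**Random-Edge** chooses the entering variable uniformly among the improving ones. More generally, a randomized rule is *$\rho$-balanced* if at every step, conditioned on the past, the probabilities of any two improving variables differ by a factor of at most $\rho$. The probabilities may depend on the instance and on the history in any way. Random-Edge is the 1-balanced rule.

**Round-Robin** is given a list of all the variables. It scans the list repeatedly, and pivots on each variable that is improving at the moment it is scanned. One pass through the list is a *sweep*.

In all the pivots that we count, the leaving variable is unique. The results therefore do not depend on how ties in the ratio test are broken.

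## 3 Minimum cost flows

Let $A$ be the incidence matrix of a connected directed graph with $m$ arcs. Then $b$ gives the supplies of the vertices, and the linear program is an uncapacitated minimum cost flow problem (see [1]). Its bases are spanning trees. An arc outside the tree closes a cycle, and its reduced cost is the cost of sending one unit around that cycle. A pivot sends flow around the cycle until the flow on some tree arc drops to zero.

We describe our networks in a compressed form. A *skeleton* is a connected directed multigraph whose edges are called *chains*. A *skeleton flow* $f$ assigns a real number, of either sign, to each chain, and has a prescribed net outflow at each vertex. Each chain $e$ has a finite nonempty set of *breakpoints* $\beta$, with weights $w_{e,\beta}>0$. The cost of $f$ is

$$\Phi(f)=\sum_e\phi_e(f_e),\qquad \phi_e(f_e)=\sum_\beta w_{e,\beta}\,|f_e-\beta| .$$

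To obtain the actual network, replace each chain $e$ by a path with one *link* for each breakpoint $\beta$. The link consists of two opposite arcs, both of cost $w_{e,\beta}$. Take any skeleton flow $f$, put a net flow of $f_e-\beta$ on each link, and let $b$ be the resulting vector of net outflows. A circulation is constant along each path. Hence the net link flows that meet the supplies $b$ are exactly those of the form $f_e-\beta$, with $f$ a skeleton flow.

A *state* consists of a spanning tree $T$ of the skeleton and a skeleton flow $f$, such that $f_e$ is a breakpoint of $e$ if and only if $e\notin T$.

**Lemma 3.1.**

1. *With respect to any basis, each chain contains at most one improving arc.*
2. *A state $(T,f)$ defines a non-degenerate feasible basis. A chain $e$ contains an improving arc if and only if $e\notin T$ and $\Phi$ decreases when a small amount of flow is pushed, in one of the two directions, around the cycle that $e$ closes with $T$.*
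3. *The pivot on this arc pushes flow in that direction until some chain on the cycle, possibly $e$ itself, arrives at a breakpoint. If only one chain does so, the leaving arc is unique and the result is again a state.*

**Proof:** A spanning tree uses at most one arc of each link, and omits at most one link of each chain. The reduced costs of the two arcs of a link add up to twice its weight. So the opposite of a tree arc is not improving, and at most one arc of an omitted link is. This proves (1).

Given a state, take from each link with non-zero net flow the arc that points along that flow. This omits one link from each chain outside $T$ and no other link, so it gives a spanning tree with positive flows. The cycle closed by the omitted link of $e$ is the expansion of the cycle that $e$ closes with $T$. Its costs in the two directions are the one-sided derivatives of $\Phi$. Finally, the flow on a link vanishes exactly when its chain is at the corresponding breakpoint. $\Box$

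We may thus speak of *improving chains* and of pivoting on a chain. An improving chain has a *direction*, namely that of its improving arc.

## 4 A high-level description of the lower bound proofs

This section is informal, and the proofs do not depend on it.

**The counter.** The counter is a network with $n$ levels between a source and a sink. Each level folds the flow: as its input grows, the amount passed to the level below first rises and then falls back to zero. As a result, the cheapest flow passes through about $2^{n+1}$ trees as its value grows. To get from one tree to the next, one chain is dropped, which cuts the tree in two, and the cheapest chain across the cut is added.

To make the flow grow, we add a very profitable return arc from the sink to the source. But then *all* chains across the cut become improving, and choosing a wrong one may skip most of the count.

**Paths as delays.** We give each chain $2\ell+1$ closely spaced breakpoints around its resting value. A chain must then be pivoted $\ell+1$ times before it can carry a substantial amount of flow. The chains across the cut run a race. The correct chain has no advantage in it, but the duration of the race becomes predictable.

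**Copies that wait for one another.** We connect $K$ copies of the counter in series, each shifted by a $1/K$ fraction of a counter step. The tree is cut in only one copy at a time. Whichever chain wins the race there, the flow grows by only about $1/K$ of a step before the next copy blocks it and a new race starts.

The first copy is now shielded from the return arc, and its improving pivots lead it back to the cheapest flow. This repair takes about as long as two races, and $K-1$ races take place before the copy is needed again.

**The lower bounds.** It suffices that all improving chains are pivoted at comparable rates. For Random-Edge this holds over $2^n$ races when $\ell=\Theta(n)$ and $K=9$, which gives $m=\Theta(n^2)$. For Round-Robin with a random list, the random choices are made only once, and $\ell=\Theta(\log n)$ is enough.

## 5 The lower bound construction

The network $G_{n,\ell,K}$ has integer parameters $n\ge2$, $\ell\ge1$ and $K\ge2$. We let

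$$\mu=3n\ell,\qquad D=6\mu,\qquad Q=KD,\qquad U_i=2^{i+1}-1,\qquad w_i=4^i\ell .$$

Note that $U_0=1$ and $U_i=2U_{i-1}+1$.

### The counter

The counter has vertices $s_i,t_i$ for $0\le i\le n$, where $s_0=t_0$. Level $i\ge 1$ consists of the four chains below, each with a *threshold* $\theta_e$. The chains $p_i,p_i'$ are *straight* and the chains $q_i,q_i'$ are *diagonal*. We call $\{p_i,q_i\}$ and $\{p_i',q_i'\}$ *pairs*.

| Chain $e$ | Endpoints | Threshold $\theta_e$ | Ideal flow $F_e(\zeta)$ |
|---|---|---|---|
| $p_i$ | $s_i\to s_{i-1}$ | $U_{i-1}$ | $\min(y_i,U_{i-1})$ |
| $q_i$ | $s_i\to t_{i-1}$ | $0$ | $\max(0,y_i-U_{i-1})$ |
| $p_i'$ | $t_{i-1}\to t_i$ | $U_{i-1}+1$ | $\min(y_i,U_{i-1}+1)$ |
| $q_i'$ | $s_{i-1}\to t_i$ | $0$ | $\max(0,y_i-U_{i-1}-1)$ |

In the last column $0\le\zeta\le U_n$, and

$$y_n=\zeta,\qquad y_{i-1}=\min(y_i,\ U_{i-1},\ U_i-y_i).$$

We have $F_{p_i}+F_{q_i}=F_{p_i'}+F_{q_i'}=y_i$ and $F_{p_i}-F_{q_i'}=F_{p_i'}-F_{q_i}=y_{i-1}$. Hence $F(\zeta)$ is a non-negative flow of value $\zeta$ from $s_n$ to $t_n$.

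**Lemma 5.1.** *There are spanning trees $T_0,\dots,T_{U_n-1}$ of the counter, each containing one chain of every pair, with the following properties.*

1. *Let $j<\zeta<j+1$. Then $F_e(\zeta)<\theta_e$ for the straight chains of $T_j$, $F_e(\zeta)>\theta_e$ for its diagonal chains, and $F_e(\zeta)=\theta_e$ for all chains outside $T_j$.*
2. *Let $1\le j<U_n$. Then $T_j$ is obtained from $T_{j-1}$ by replacing one chain $o_j$ with another chain $g_j$. The forest $R_j=T_{j-1}\cap T_j$ separates $s_n$ from $t_n$, and $|F_e(j)-\theta_e|\ge1$ for all $e\in R_j$.*

**Proof:** Call $U_{i-1}$ and $U_{i-1}+1$ the *critical values* of level $i$. They lie strictly between $0$ and $U_i$.

By downward induction on $i$, the value $y_i$ is an integer whenever $\zeta$ is. Moreover, on each interval $[j,j+1]$ it is either affine with slope $\pm1$, or constant and equal to $0$ or $U_i$. So $y_i$ is never critical when $j<\zeta<j+1$. In this range exactly one chain of each pair is off its threshold, on the side stated in (1). Let $T_j$ consist of these chains. Every vertex other than $s_0$ is joined by exactly one of them to the level below, so $T_j$ is a spanning tree.

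Now let $\zeta=j$, where $1\le j<U_n$. If $y_i\in[1,U_i-1]$ is not critical, then $y_{i-1}\in[1,U_{i-1}-1]$, and locally $y_{i-1}$ depends on $y_i$ with slope $\pm1$. Both integers in $[1,U_1-1]$ are critical for level 1. Hence some $y_i$ is critical, and for the largest such $i$ it passes through its critical value with slope $\pm1$. We then have $y_{i-1}=U_{i-1}$, and all lower values are $0$, so no other level is critical.

Thus exactly one pair changes its tree chain at $j$. The tree chains of the other pairs are off their thresholds at $j$, by at least 1 since $F(j)$ is integral. Finally, on $[j,j+1]$ the flow changes only along the path from $s_n$ to $t_n$ in $T_j$. It changes on $g_j$, so $g_j$ lies on this path. $\Box$

### Breakpoints and costs

A chain $e$ of level $i$ has the breakpoints $Q\theta_e+h$, for the integer *offsets* $-\ell\le h\le\ell$. The *center* $Q\theta_e$ has weight $w_i-2\ell$, and the other $2\ell$ breakpoints have weight 1. The interval $[Q\theta_e-\ell,\,Q\theta_e+\ell]$ is the *zone* of $e$.

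A straight chain has one more breakpoint, at $-2Q$, of weight $w_i$. This breakpoint will never be reached, so it simply adds $w_i$ to the slope of $\phi_e$.

A chain is *clear* if its flow exceeds $-2Q$, and lies below the zone for a straight chain, or above the zone for a diagonal chain. The slopes of $\phi_e$ that we need are as follows.

| | When clear | Just below the center | Just above the center |
|---|---|---|---|
| Straight | $0$ | $w_i-(w_i-2\ell)$ | $w_i+(w_i-2\ell)$ |
| Diagonal | $w_i$ | $-(w_i-2\ell)$ | $w_i-2\ell$ |

Fix a *position* $j$, where $1\le j<U_n$. A chain is *crossing* if it joins the two components of $R_j$. The chains $o_j$ and $g_j$ are crossing, and there are at most $2n+1\le3n$ crossing chains in all.

For a crossing chain $g$, let $\chi_g$ be the signed incidence vector of the path from $s_n$ to $t_n$ in $R_j\cup\{g\}$. Given a *displacement* $\xi_g$ for each crossing chain, let

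$$f_j(\xi)=QF(j)+\sum_g\xi_g\chi_g .$$

This is a flow of value $Qj+\sum_g\xi_g$. A crossing chain $g$ carries $Q\theta_g\pm\xi_g$, and the other chains outside $R_j$ are at their centers. We say that $g$ moves *forward* when $\xi_g$ increases.

The ideal flow is a special case. For $j\le\zeta\le j+1$, the flow $QF(\zeta)$ is obtained by displacing only $g_j$, by $Q(\zeta-j)$. For $j-1\le\zeta\le j$, it is obtained by displacing only $o_j$, again by $Q(\zeta-j)$.

Suppose that $\|\xi\|_1<Q-\ell$. Then all flows exceed $-2Q$, and by Lemma 5.1 all chains of $R_j$ are clear. In this range the cost of $f_j(\xi)$ is therefore a constant plus $\sum_g\psi_g(\xi_g)$, where each $\psi_g$ is convex and piecewise linear, with breakpoints $-\ell,\dots,\ell$. Let $\lambda_g$ be the slope of $\psi_g$ to the right of $\ell$.

**Lemma 5.2.** *Let $\|\xi\|_1<Q-\ell$.*

1. *If $e\notin R_j$ is not crossing, then pushing flow around the cycle that $e$ closes with $R_j$ increases the cost of $f_j(\xi)$, in both directions.*
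2. *Every crossing chain $g\ne g_j$ satisfies $\psi_g'(0^-)<\lambda_{g_j}<\psi_g'(0^+)$.*

**Proof:** First consider the flow in which only $g_j$ is displaced, by $\ell+1$. All chains of $T_j$ are then clear, and all other chains are at their centers.

Let $e\notin T_j$ be a chain of level $i$. Its cycle consists of $e$, the other chain of its pair, and the tree path between $s_{i-1}$ and $t_{i-1}$. Raising the flow on one chain of the pair lowers it on the other. By the table of slopes, the two together cost $w_i-2\ell$ per unit, in either direction. The tree path uses at most two chains of each level below $i$. Its cost per unit is thus, in absolute value, at most

$$2\sum_{1\le i'<i}w_{i'}=\tfrac23(4^i-4)\ell<w_i-2\ell .$$

So both directions increase the cost. For a non-crossing chain this gives (1), as the slopes on $R_j$ do not depend on $\xi$. For a crossing chain $g$ the cycle is $\chi_g-\chi_{g_j}$, and we get (2). $\Box$

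### The ring

Take $K$ copies of the counter, numbered $0,\dots,K-1$, and identify $t_n$ of each copy with $s_n$ of the next. Add a *return chain* from $t_n$ of the last copy to $s_n$ of the first. It has a single breakpoint, at $QU_n$, whose weight $\Lambda$ is one more than the total weight of all other links.

Each of the $K-1$ identified vertices absorbs $D$ units, and $t_n$ of the last copy supplies $(K-1)D$ units. Thus, if the return chain carries $z$, then copy $k$ carries a flow of value $z-kD$.

The network $G_{n,\ell,K}$ is the expansion of this skeleton. It has $\Theta(n\ell K)$ arcs and positive costs. Its costs and supplies are integers with $O(n+\log(\ell K))$ bits.

The network is planar and has treewidth at most 3. Indeed, add an edge $s_it_i$ to the levels up to $i$, where $i\ge2$. The result is a complete graph on $s_i,t_i,s_{i-1},t_{i-1}$ in which the edge $s_{i-1}t_{i-1}$ is replaced by the lower levels. The ring arises from a cycle by the same kind of replacement. These replacements (2-sums) preserve both properties, as do subdividing and doubling edges.

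**Definition 5.3 (Regular states).** Let $2K-1\le\tau\le KU_n-1$. For $0\le d<K$, write $\tau-d=jK+k$ with $0\le k<K$. We say that in *stage* $\tau$, copy $k$ has *age* $d$ and position $j$. A *regular state* of stage $\tau$ is specified as follows.

- In each copy of positive age, one crossing chain is chosen as the *carrier*.
- Every other crossing chain, in every copy, is given an integer displacement in $[-\ell,\ell]$.
- Each copy carries the flow $f_j(\xi)$. The value $z$ and the displacements of the carriers are determined by flow conservation, which for the copy of age $d$ reads
$$\sum_g\xi_g=z-(\tau-d)D. \tag{$*$}$$
- The tree consists of the return chain, the forests $R_j$, and the carriers.

A copy is *settled* if its carrier is $g_j$ and all its other displacements are $0$. The copy of age $K-1$ is the *oldest*.

**Lemma 5.4.** *A regular state is a state. In it $z<QU_n$, every carrier has displacement greater than $\ell$, and $\|\xi\|_1<Q-\ell$ in every copy.*

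**Proof:** In each copy, the displacements of the non-carriers have total absolute value at most $\mu$. Applying $(*)$ with $d=0$ gives $|z-\tau D|\le\mu$, so $z<QU_n$. In the copy of age $d\ge1$, the displacement of the carrier is then within $2\mu$ of $dD$. It is therefore at least $4\mu>\ell$, and

$$\|\xi\|_1\le(K-1)D+3\mu=Q-3\mu<Q-\ell .$$

It follows that no tree chain is at a breakpoint, while all other chains are. The tree spans each copy of positive age, and the return chain reconnects the two parts of the copy of age 0. $\Box$

The initial basis $B_0$ is the regular state of stage $2K-1$ in which the copy of age 0 has all its displacements equal to $0$, and all other copies are settled.

**Lemma 5.5.** *In a regular state, only crossing chains that are not carriers can be improving. Consider a copy at position $j$.*

1. *If its age is $0$, then all its crossing chains are improving in the forward direction.*
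2. *If its carrier is a chain other than $g_j$, then $g_j$ is improving in the forward direction, and no chain with $\xi_g\le0$ is improving in the backward direction.*
3. *If its carrier is $g_j$, then a non-carrier $g$ is improving if and only if $\xi_g\ne0$, and its direction is toward $0$.*

**Proof:** The first claim follows from Lemma 5.2(1). In case (1), a forward move increases $z$. This gains $\Lambda$ per unit, which outweighs all other links together.

Otherwise, let $h$ be the carrier. The cycle of $g$ is $\chi_g-\chi_h$. A forward move costs $\psi_g'(\xi_g^+)-\lambda_h$ per unit, and a backward move costs $\lambda_h-\psi_g'(\xi_g^-)$.

If $h\ne g_j$, then convexity and Lemma 5.2(2) give

$$\lambda_h\ge\psi_h'(0^+)>\lambda_{g_j}\ge\psi_{g_j}'(\xi_{g_j}^+),$$

so $g_j$ is improving in the forward direction. For $g\ne g_j$ with $\xi_g\le0$ we have $\psi_g'(\xi_g^-)\le\psi_g'(0^-)<\lambda_{g_j}<\lambda_h$. This proves (2).

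If $h=g_j$, then by Lemma 5.2(2) all slopes of $\psi_g$ to the left of $0$ are smaller than $\lambda_h$, and all slopes to the right of $0$ are larger. This proves (3). $\Box$

**Lemma 5.6.** *Consider a pivot on a chain $g$ in a regular state of stage $\tau$. In each of the following cases the leaving arc is unique and the result is a regular state. Carriers, and displacements of non-carriers, change only as described.*

1. *Unless $g$ moves forward from $\xi_g=\ell$, the pivot changes $\xi_g$ by one.*
2. *If $g$ moves forward from $\ell$ in a copy of positive age, then $g$ becomes the carrier, and the old carrier is left with displacement $\ell$.*
3. *Suppose that $g$ moves forward from $\ell$ in the copy of age $0$, that $\tau<KU_n-1$, and that the oldest copy is settled. Then stage $\tau+1$ begins, and $g$ becomes the carrier of its copy. The oldest copy moves from its position $j$ to position $j+1$ and gets age $0$. Its displacements are then all $0$, except that $\xi_{o_{j+1}}=-\ell$.*

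**Proof:** By Lemma 5.5 no chain moves backward from $-\ell$. So in each case the statement describes a regular state.

The flow of this state agrees with the current flow on all non-tree chains other than $g$. In case (3), this holds in the oldest copy because both flows there have the form $QF(\zeta)$ with $j<\zeta<j+1$. The new flow is therefore obtained by pushing flow around the cycle of $g$, in its improving direction. By Lemma 3.1(3), it remains to check that no chain meets a breakpoint on the way, and that exactly one does at the end.

Consider a chain that is in the tree both before and after. By Lemma 5.4, it is clear at both times, or it is a carrier with displacement above $\ell$ at both times, or it is the return chain with $z<QU_n$. (In case (3) the chains of $R_{j+1}$ in the oldest copy are clear beforehand, since all of $T_j$ is clear in a settled copy.) Its flow thus starts and ends inside the same linear piece of its cost function.

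In case (1) the tree does not change, and $g$ moves to an adjacent breakpoint. In cases (2) and (3), the chain $g$ moves away from its zone and meets no breakpoint. The chain that leaves the tree is the old carrier or $o_{j+1}$, respectively. It moves from outside its zone to the nearer end of the zone. $\Box$

## 6 Lower bound for Random-Edge

**Theorem 6.1.** *Let $n\ge2$ and $\rho\ge1$ be integers, and let $\ell=32\rho n$ and $K=8\rho+1$. When run on $G_{n,\ell,K}$ from $B_0$, every $\rho$-balanced rule makes at least $2^n$ pivots with probability at least $1-74\rho n3^{-n}$. The network has $m=\Theta(\rho^2n^2)$ arcs. In particular, Random-Edge makes $2^{\Omega(\sqrt m)}$ pivots with probability $1-2^{-\Omega(\sqrt m)}$.*

We first isolate the property of a run that the proof needs. Each chain of a counter has two *exit sequences* of $\ell+1$ arcs. One consists of the flow-increasing arcs of the links with offsets $0,1,\dots,\ell$. The other consists of the flow-decreasing arcs of the links with offsets $0,-1,\dots,-\ell$.

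**Definition 6.2 (Good epochs).** Let a run be divided into consecutive, possibly empty, *epochs*. An epoch is *$\alpha$-good* if it satisfies two conditions.

- **(F)** Every chain that is improving, in one fixed direction, in all bases of the epoch (including the first and the last) is pivoted at least $\alpha$ times during the epoch.
- **(S)** There is no exit sequence whose arcs all enter the basis, in their order, during the epoch.

The heart of the proof is the following deterministic statement.

**Lemma 6.3.** *Let $\alpha\ge1$ and $K\ge2\lceil(\ell+1)/\alpha\rceil+1$. If the first $2^n$ epochs of a run from $B_0$ are $\alpha$-good, then all bases in these epochs are regular, and each of these epochs contains a pivot.*

We derive the theorem from it first.

**Proof of Theorem 6.1:** There are $M=4nK+1\le37\rho n$ chains. By Lemma 3.1(1), the rule in effect chooses among the improving chains.

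We insert idle steps into the run, as follows. At each *tick*, let $p_{\max}\ge1/M$ be the largest probability that the rule assigns to a chain. With probability $1/(Mp_{\max})$ we let the rule make its next pivot, and otherwise we do nothing. After termination all ticks are idle. This does not change the distribution of the sequence of pivots. Conditioned on the past, each improving chain is now pivoted at a given tick with probability between $1/(\rho M)$ and $1/M$.

Let each epoch consist of $16\rho nM$ ticks, and let $\alpha=8n+1$. Fix an epoch and a chain $e$.

The number of pivots on $e$ is stochastically dominated by a binomial variable with mean $16\rho n=\ell/2$. By the Chernoff bound, it reaches $\ell$ with probability at most $e^{-16\rho n/3}\le e^{-2n}$. If it does not, then $e$ does not violate (S).

The number of ticks at which $e$ is either pivoted or not improving stochastically dominates a binomial variable with mean $16n$. It is at most $8n$ with probability at most $e^{-2n}$. If it is larger, then $e$ does not violate (F).

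Hence the first $2^n$ epochs are all $\alpha$-good, except with probability at most

$$2^n\cdot M\cdot2e^{-2n}\le74\rho n3^{-n}.$$

Since $\lceil(\ell+1)/\alpha\rceil\le4\rho$, Lemma 6.3 applies. $\Box$

**Proof of Lemma 6.3:** A forward pivot from displacement $\ell$ in the copy of age 0 is said to *close* the stage, and is counted as its last pivot. By Lemma 5.6, the run remains regular until a closing pivot is made either in stage $KU_n-1$, or while the oldest copy is not settled. Suppose that such a pivot occurs within the first $2^n$ epochs. Consider the first one, and let $\tau$ be its stage.

When a stage begins, all displacements in the copy of age 0 are at most $0$. By Lemmas 5.5(1) and 5.6(1), they only increase during the stage, one unit at a time. So all arcs of an exit sequence of the closing chain enter during the stage, in their order. By (S), *the first and the last pivot of each stage lie in different epochs*.

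In particular, $\tau-(2K-1)<2^n$. Since $(KU_n-1)-(2K-1)=K(2^{n+1}-3)\ge2^n$, we have $\tau<KU_n-1$. So the oldest copy is not settled. Let $j$ be its position.

A settled copy has no improving chains, so it remains settled until it next gets age 0. Our copy is therefore not one of those that have been settled since $B_0$. It follows that stage $\tau-K+1$ is part of the run, and that the copy began this stage with age 0 and with $\xi_{g_j}=0$.

If the first pivot of that stage lies in epoch $u$, then the closing pivot of stage $\tau$ lies in epoch $u+K$ or later. Thus at least $K-1\ge2a$ complete epochs lie between the two pivots, where $a=\lceil(\ell+1)/\alpha\rceil$.

As long as $g_j$ is not the carrier, it is improving in the forward direction, by Lemma 5.5(1) and (2). It becomes the carrier with its $(\ell+1)$-st pivot. By (F), this has happened by the end of the first $a$ of these epochs.

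From then on Lemma 5.5(3) applies. No other chain of the copy can move forward from $\ell$, so $g_j$ remains the carrier. Every other crossing chain is improving toward $0$ until it gets there, which takes at most $\ell$ pivots, and it then stays there. By (F), all these chains are at $0$ after $a$ more epochs. The copy is thus settled before the closing pivot of stage $\tau$, a contradiction.

So all bases in the first $2^n$ epochs are regular. A regular state has an improving chain, by Lemma 5.5(1). An epoch without a pivot would therefore violate (F). $\Box$

## 7 Lower bound for Round-Robin

**Theorem 7.1.** *Run Round-Robin on $G_{n,\ell,K}$ from $B_0$.*

1. *Let $\ell=64\lceil\ln n\rceil$ and $K=19$, and list the arcs in a uniformly random order. With probability at least $1-152/n$, the number of pivots is at least $2^n=2^{\Omega(m/\log m)}$.*
2. *Let $\ell=1$ and $K=5$, and list the arcs in non-decreasing order of cost. The number of pivots is at least $2^n=2^{\Omega(m)}$.*

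**Proof:** Suppose that a chain is improving in a fixed direction throughout a sweep. Its omitted link does not change unless the chain is pivoted. So if it were not pivoted, one of its arcs would be improving during the entire sweep, and this arc would enter when scanned. Hence an epoch of $\alpha$ sweeps always satisfies (F).

For (1), let each epoch consist of $\alpha=\ell/8$ sweeps. Then $\lceil(\ell+1)/\alpha\rceil=9$. Split the first $\ell$ arcs of an exit sequence into $\ell/2$ pairs of consecutive arcs. Call a pair *inverted* if its second arc precedes its first arc in the list. If $r$ pairs are inverted, at least $r+1$ sweeps are needed for the sequence to enter in order.

The pairs are inverted independently, each with probability $1/2$. By the Chernoff bound, $r<\ell/8$ with probability at most $e^{-\ell/32}\le n^{-2}$. There are $8nK=152n$ exit sequences. So with probability at least $1-152/n$, condition (S) holds in all epochs, and Lemma 6.3 applies.

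For (2), let each epoch be a single sweep, so that $\alpha=1$. An exit sequence consists of an arc of cost $w_i-2\ge2$ followed by an arc of cost 1. These appear in the list in the opposite order. So (S) holds, and Lemma 6.3 applies again. $\Box$

## 8 Transportation problems and the dual algorithm

Let $G=(V,E)$ be one of our networks.

**Corollary 8.1.** *Random-Edge makes $2^{\Omega(\sqrt N)}$ pivots, with high probability, on some transportation problems with $N$ sources and $N$ sinks.*

**Proof:** Let $L$ exceed the total supply of $G$. For each $v\in V$, create a source $v^+$ with supply $b_v+L$ and a sink $v^-$ with demand $L$. The arc $(v^+,v^-)$ has cost 0, and the arc $(u^+,v^-)$ has cost $c_{uv}$ if $(u,v)\in E$. Every other source-sink arc costs more than all arcs of $G$ together.

Extend a feasible basis of $G$ by all the arcs $(v^+,v^-)$. Such an arc carries $L$ minus the inflow of $v$, which is positive, so it never leaves the basis. The expensive arcs are never improving. The pivots are thus the same as in $G$, and $N=|V|=\Theta(m)$. $\Box$

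The *dual* network simplex algorithm maintains a spanning tree with non-negative reduced costs. In each step it removes a tree arc with negative flow. Dual Random-Edge chooses this arc uniformly at random.

**Corollary 8.2.** *Dual Random-Edge makes $2^{\Omega(\sqrt m)}$ pivots, with high probability, on some planar networks with $m$ arcs.*

**Proof:** Let $G^*$ be the directed planar dual of $G$, and identify the arcs of the two graphs. The circulations of each graph are the potential differences of the other, and complements of spanning trees are spanning trees. Take the flow of $B_0$ as the cost vector of $G^*$, and choose the supplies of $G^*$ so that $c$ is a feasible flow.

Let $B$ be a spanning tree of $G$. The flow of the tree $E\setminus B$ in $G^*$ differs from $c$ by a potential difference of $G$, and vanishes on $B$. It is therefore the vector of reduced costs of $B$. In the same way, the reduced costs of $E\setminus B$ are the flows of $B$. Fundamental cuts in $G^*$ are fundamental cycles in $G$, so the two ratio tests also coincide. Hence dual Random-Edge, started from $E\setminus B_0$, mirrors Random-Edge on $G$. $\Box$

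## 9 Concluding remarks and open problems

Our networks have exponentially large supplies. An argument in the style of Kitahara and Mizuno [13] shows that this is unavoidable. Suppose that the data are integers, the total supply is $U$, the costs are at most $C$ in absolute value, and no basis is degenerate. If the current cost is $\Delta$ above the optimum, then some arc has reduced cost at most $-\Delta/(mU)$, because an optimal basic flow is at most $U$ on every arc. Random-Edge picks this arc with probability at least $1/m$, and then pushes at least one unit. It therefore makes $O(m^2U\log(mUC))$ pivots in expectation.

For $\rho=1$, the networks of Theorem 6.1 have $U=2^nn^{O(1)}$. They can be made non-degenerate without affecting the pivots of Lemma 5.6: multiply the supplies by $2|V|$, add 1 to each of them, and subtract $|V|$ from one of them. As a function of $U$, our lower bound is thus tight up to factors that are polynomial in the length of the input.

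As a function of $m$, a gap remains. We do not know whether Random-Edge makes $2^{\tilde O(\sqrt m)}$, or even $2^{o(m)}$, expected pivots on every network.

Our proof does not cover Zadeh's least-entered rule (see [6]), which favors rarely used chains and so need not satisfy (F). It would be interesting to know whether a similar ring of counters can defeat that rule as well.
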